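\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\C}{\mathcal C}
\newcommand{\x}{{\bf x}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{\bf Free-Fermion Behavior of Dilute Steps\\ on the Three-Dimensional Ising Crystal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The steps on a slightly tilted crystal surface have long been believed to behave like the world lines of impenetrable particles in one dimension. This picture leads to the Gruber-Mullins-Pokrovsky-Talapov law for the surface free energy, whose mathematical support has so far come from exactly solvable models. We prove the law for the three-dimensional Ising model at every sufficiently low, fixed temperature and for every direction of the steps. At slope $s\to0$ the free energy of the interface is $\sigma(0)+\tau s+\pi^2s^3/(6\kappa)+o(s^3)$, where $\tau$ is the step free energy and $\kappa$ is the step stiffness. Consequently the equilibrium crystal leaves each of its six facets with the exponent $3/2$, and with an amplitude determined by the curvature of the facet's edge.

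The proof carries over to interfaces the method by which Lieb, Seiringer and Yngvason derived the Girardeau-Tonks energy of a Bose gas in a thin trap. A version of Dyson's Lemma shows that crossings of steps, and any attraction between them, do not contribute to the cubic term.
\end{abstract}

\section{Introduction}

A crystal in equilibrium at low temperature has flat facets joined by rounded parts. Near a facet the rounded surface is a staircase of wide terraces, separated by steps of atomic height. Gruber and Mullins \cite{GM} observed that the steps lose entropy by obstructing each other, and that the loss is proportional to the cube of their density. Pokrovsky and Talapov \cite{PT} found the same power for domain walls in adsorbed layers by treating the walls as free fermions. For a crystal this means that the surface bends away from the facet with the exponent $3/2$ \cite{JST}, a prediction that has been tested on lead \cite{RWHM}. The amplitude is also expected to be universal \cite{AAY}.

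These statements have been confirmed in solvable cases, among them the six-vertex model \cite{JST}, dimer models \cite{KOS} and the zero temperature limit of the Ising crystal \cite{CK,FS}. For the Ising model at positive temperature the Wulff construction has been justified \cite{Bo,CP}. At low temperature it is known that facets exist \cite{BEF}, and Miracle-Sol\'e \cite{MS} identified the term linear in the slope with the step free energy. As far as we know, not even the order of the next term has been established. The closest results concern a fixed number of steps in the solid-on-solid model, to leading order \cite{CMT}, a single contour near a wall \cite{IST}, and a tilted solid-on-solid surface with an added potential \cite{LL}. See \cite{IV} for a survey.

The difficulty is that Ising steps are not free fermions. They have overhangs, they can cross, and they interact through fluctuations of the terraces and of the bulk, possibly attractively. At low temperature these effects are small but {\it fixed}, whereas the quantity to be computed, per unit length of a step, tends to zero with the slope. Thus they cannot simply be estimated as error terms.

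We place spins $\pm1$ on the unit cubes with corners in $\Z^3$. Let $u\in\R^2$ and let $\Lambda\subset\R^2$ be a finite union of unit squares. The spins in $\Lambda\times[-H,H]$ are free. Any other cube, with center $(x,y,z)$, has spin $+1$ if $z<u\cdot(x,y)$ and $-1$ otherwise. Each face of a free cube that separates unequal spins has weight $e^{-\beta}$, so that $\beta=2J/k_BT$ in the usual notation. Let $Q^u_\Lambda$ be the limit as $H\to\infty$ of the partition function divided by the one with all boundary spins $+1$. The free energy of the interface per unit of projected area, in units of $k_BT$, is
\begin{equation}\label{sigma}
\sigma(u)=-\lim |\Lambda|^{-1}\ln Q^u_\Lambda\ ,
\end{equation}
where $\Lambda$ runs through lattice approximations of the dilates of a parallelogram. We use the standard facts that the limit exists, does not depend on the parallelogram, has the symmetries of the square, and is convex in $u$ (see \cite{MMR}). The surface tension is $\sigma(u)/\sqrt{1+|u|^2}$. We write $e_\theta=(-\sin\theta,\cos\theta)$.

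\begin{thm}[Pokrovsky-Talapov law]\label{T1}
There is a $\beta_0$ such that the following holds for every $\beta\geq\beta_0$. There is a positive, periodic, real analytic function $\tau$, with $\kappa:=\tau+\tau''>0$, such that
\begin{equation}\label{main}
\boxed{\quad\sigma(se_\theta)=\sigma(0)+\tau(\theta)\,s+\frac{\pi^2}{6\,\kappa(\theta)}\,s^3+o(s^3)\quad}
\end{equation}
as $s\downarrow0$, uniformly in $\theta$.
\end{thm}

To understand (\ref{main}), regard $x$ as imaginary time. A single step diffuses with some variance $D$ per unit time, so it is a particle with kinetic energy $-\frac D2\partial^2$. Impenetrable particles of density $\rho$ have the Girardeau-Tonks energy density $\frac D2\cdot\frac{\pi^2}3\rho^3$ \cite{Gi}, and this is the cubic term.

Lieb, Seiringer and Yngvason \cite{LSY} derived the same energy density for a three-dimensional Bose gas in a thin trap, where the particles are likewise neither one-dimensional nor unable to pass each other. (Agerskov, Reuvers and Solovej \cite{ARS} have used their method for general repulsive potentials in one dimension.) We adopt their strategy, which has three parts.
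\begin{itemize}
\item Degrees of freedom with a gap are eliminated. In \cite{LSY} these are the transverse modes. Here they are the overhangs of a step and the fluctuations that dress it.
\item Kinetic energy and interaction are treated together. Dyson's Lemma \cite{Dy,LY} trades a hard potential and kinetic energy for a soft potential. Our version trades the cost of crossing for a soft repulsion that dominates the attraction.
\item Sharp bounds are proved only for a fixed number $n$ of particles, with no control of the dependence on $n$. The large system is then assembled from such groups.
\end{itemize}
Neumann bracketing is not available for steps. We therefore form the groups by label, not by position, and hold each group together by a pressure.

Section 2 converts the Ising interface into a gas of random walks. Section 3 contains the bounds for $n$ walks, and Section 4 derives Theorem~\ref{T1} from them. In Section 5 we obtain the shape of the crystal. Three combinatorial lemmas are proved in the Appendix.

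Throughout, $\beta$ exceeds a large absolute constant, and $C,c>0$ denote absolute constants. The constants in $O(\cdot)$ may depend on everything except the size of $\Lambda$.

\section{The gas of steps}

\subsection{Steps and their interaction}

Let $u=\rho(-v,1)$ with $|v|\leq5/4$ and $0<\rho<1/10$. Take large integers $N$ and $T$, and set $M=N/\rho$ and $\Sigma=[1,T]\times\R$. Let $\Lambda$ consist of the unit squares in $\Sigma$ whose centers satisfy $0\leq y-vx<M$. The cubes between heights $k-1$ and $k$ form {\it slice} $k$, the cubes over a square form a {\it column}, and $[x,x+1]\times\R$ is {\it row} $x$.

In each slice we draw the edges that separate unequal spins. Where four of them meet we join north to west and south to east. Over $\Lambda$ the edges then form closed {\it loops} and, for $1\leq k\leq N$, exactly one open path $\gamma_k$, the $k$-th {\it step}. It has the $+$ spins on its left. It enters $\Sigma$ through row $0$ at height $y=(k-\frac12)/\rho$ and leaves through row $T$ at height $(k-\frac12)/\rho+vT$, in both cases up to an error of at most 2.

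A {\it contour} is any path that crosses $\Sigma$ in this way, with arbitrary terminal heights, uses no edge twice, and obeys the joining rule at vertices it visits twice. Let $|\gamma|$ be the number of its visits to vertices in $\Sigma$. Its position $Y(x)$ at time $x\in\{0,\dots,T\}$ is the sum of the heights of its edges across row $x$, counted negatively for edges that point to the left. Thus $Y(x)-Y(x-1)$ is its net vertical displacement along the line with abscissa $x$.

Below, $\Gamma=(\gamma_1,\dots,\gamma_N)$ runs over all $N$-tuples of contours in $\Lambda$ with the prescribed terminal edges. They may cross. For a spin configuration, let $\ell$ be the total length of the loops, and let $|\Lambda|+o$ be the number of horizontal faces over $\Lambda$ that separate unequal spins. Define
\[
\Delta(\Gamma)=\min\{\ell+o\ :\ \hbox{configurations with steps }\Gamma\}\ .
\]
The letter $B$ denotes a closed, nondegenerate lattice rectangle, and $|\partial B|\geq4$ is its perimeter. With $N_B$ the number of steps that meet $B$, let
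\[
\delta(B)=e^{-\beta|\partial B|/3}\ ,\qquad A(\Gamma)=\sum_{B\subset\Sigma}\delta(B)\,[N_B-1]_+\ .
\]

\begin{prop}[From spins to steps]\label{P1}
There are $\beta_1\in[\beta,\beta+\frac12]$ and a translation invariant function $\Phi(B,\gamma)$, both determined by $\beta$, with the following properties. The value $\Phi(B,\gamma)$ depends only on the oriented edges of $\gamma$ with an endpoint in $B$, it vanishes if there are none, and $|\Phi(B,\gamma)|\leq\delta(B)$. With
\[
w(\gamma)=\exp\Big(-\beta_1|\gamma|+\sum_{B\subset\Sigma}\Phi(B,\gamma)\Big)
\]
we have
\begin{align}
Q^u_\Lambda/Q^0_\Lambda&\geq e^{-O(T+M)}\sum_{\Gamma\ {\rm pairwise\ disjoint}}e^{-3A(\Gamma)}\prod_kw(\gamma_k)\ ,\label{Qlow}\\
Q^u_\Lambda/Q^0_\Lambda&\leq e^{O(T+M)}\sum_{\Gamma}e^{5A(\Gamma)-8\Delta(\Gamma)}\prod_kw(\gamma_k)\ .\label{Qup}
\end{align}
\end{prop}

The next lemma uses $\Delta$ to reduce everything to steps with consecutive labels. Let $g_k(x)=Y_{k+1}(x)-Y_k(x)$, and let $A_k$ be the sum of $\delta(B)$ over the $B\subset\Sigma$ that meet both $\gamma_k$ and $\gamma_{k+1}$.

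\begin{lem}\label{L1}
For every $\Gamma$ and $R\geq1$, with sums over $1\leq k<N$ and $1\leq x\leq T$,
\[
A\leq\sum_kA_k+\Delta\ ,\qquad\sum_{k,x}1_{g_k(x)<0}\leq\Delta\ ,\qquad\sum_{k,x}\min\{[g_k(x)]_+,R\}\leq(M+1)T+R\Delta\ .
\]
\end{lem}

\subsection{Proof of Proposition~\ref{P1}}

The argument is a variant of Dobrushin's decomposition into walls \cite{Do}, with decorations as in \cite{HKZ,MS}. The device that makes the decorations positive is from \cite{DKS}. The main difference is that defects touching several steps are estimated and not expanded.

We use the cluster expansion in the following form \cite{KP}. Consider a gas of finite connected unions $S$ of lattice edges and faces, which interact only by being disjoint. Let $|S|$ count the faces of $S$ in three dimensions and its vertices in two. There is an absolute $c_0$ such that, if the activities satisfy $|z(S)|\leq e^{-c_0|S|-d(S)}$ with $d\geq0$, then the logarithm of the partition function is a sum over clusters, i.e., multisets with connected union. Each term depends only on the activities of the members of the cluster. The absolute values of the terms, multiplied by $e^{\sum d(S)}$, sum to at most 1 over the clusters that contain a given vertex.

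\medskip
{\it Step 1: The bulk.} The faces that separate unequal spins form one infinite connected set, the interface, together with finite closed surfaces. Let $I$ be the set of faces of the interface that belong to cubes over $\Lambda$. Summation over the closed surfaces gives
\[
Q^u_\Lambda=\sum_I\exp\Big(-\beta|I|-\sum_{\C\cap I\neq\emptyset}\varphi_\Lambda(\C)+O(T+M)\Big)\ .
\]
Here $\C$ runs over finite connected unions of closed surfaces, and $|\varphi_\Lambda(\C)|\leq e^{-0.9\beta|\C|}$. For $\C$ over the interior of $\Lambda$, $\varphi_\Lambda(\C)$ is translation invariant and independent of $\Lambda$. The error term comes from clusters that touch only the fixed outer part of the interface.

To each $-\varphi_\Lambda(\C)$ we add $e^{-0.9\beta|\C|}$ times the number of faces of $I$ that touch $\C$. The added terms sum to $(\beta_1-\beta)|I|$, which defines $\beta_1$. The exponential of each modified term is $1+\zeta(\C,I)$ with $0\leq\zeta\leq e^{-0.8\beta|\C|}$. Multiplying out, we get a sum over {\it decorated interfaces}, consisting of $I$ and a set of $\C$'s that touch it. Their weight is
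\[
e^{-\beta_1(|\Lambda|-N)}\,W\prod_ke^{-\beta_1|\gamma_k|}\ ,\qquad W=e^{-\beta_1(\ell+o)}\prod\zeta(\C,I)\ ,
\]
where $\Gamma$, $\ell$ and $o$ refer to the spin configuration that has the interface $I$ and no finite closed components.

The {\it defects} are the faces of loops, the horizontal faces of $I$ in columns that contain more than one, and the decorations. Their projection to the plane is the {\it shadow}, and its connected components are the {\it spots}. For a spot $S$, let $\delta(S)$ be $\delta$ of the smallest rectangle containing $S$.

\begin{lem}\label{L2}
The sum of $We^{8(\ell+o)}$ over the decorated interfaces with given steps $\Gamma$ and given spots $S_1,S_2,\dots$ is at most
\[
e^{A(\Gamma)}\prod_i\delta(S_i)e^{-\beta|S_i|/200}\ .
\]
The same bound, with $A=0$, holds over the whole plane for interfaces with no step, or with one step that is continued by horizontal half-lines.
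\end{lem}

{\it Step 2: Simple spots.} Call a spot {\it simple} if it does not meet $\partial\Lambda$ and meets at most one step. Let $\hat S$ be a simple spot $S$ with its holes filled in. A step that meets $\hat S$ also meets $S$, so all spots inside $\hat S$ are simple.

The boundary of a thin neighborhood of $\hat S$ is a closed curve that avoids the shadow. It passes through all squares that touch $\hat S$ without lying in it. Each of the corresponding columns has a single horizontal face, and along the curve the height of this face changes only when the curve crosses a step. If that step is $\gamma_k$, the two heights are $k-1$ and $k$. Hence these columns agree with a {\it reference configuration}, which is either a flat terrace or two terraces separated by $\gamma_k$.

We {\it erase} $S$ by replacing the columns over $\hat S$ by those of the reference configuration and deleting the decorations over $\hat S$. This changes neither $\Gamma$ nor any column that touches a spot outside $\hat S$. It creates no finite component of the interface. Indeed, such a component would consist of defects and lie over one spot, and its presence is decided by the columns touching that spot.

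Erase all simple spots, innermost first. Each time, record the erased columns and decorations, up to a vertical shift, as an interface that has only this spot and at most one step. What is left has no simple spots, and we call it {\it reduced}. Conversely, take a reduced interface and records whose spots are simple for $\Gamma$, mutually disjoint and disjoint from its shadow. They can be inserted in exactly one way, outermost first, because before each insertion the columns touching $\hat S$ agree with a reference configuration. The factor $W$ is multiplicative under this bijection.

Let $z_\Gamma(S)$ be the sum of $W$ over the records with spot $S$, and let $z_\Gamma(S)=0$ if $S$ is not simple. Let $\Xi(\Gamma)$ be the partition function of disjoint spots with these activities. Since all weights are nonnegative, the sum of $W$ over the decorated interfaces with steps $\Gamma$ satisfies
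\[
\sum W\leq\Xi(\Gamma)\sum_{\rm reduced}W\ .
\]
The sum of $e^{-\beta|S|/200}$ over the spots with a given smallest rectangle is at most 1. A spot that is not simple meets either $\partial\Lambda$ or two steps. Lemma~\ref{L2} therefore gives
\begin{equation}\label{Wup}
\sum W\leq\Xi(\Gamma)\,e^{2A(\Gamma)-8\Delta(\Gamma)+O(T+M)}\ .
\end{equation}
If the steps are pairwise disjoint, there is a reduced interface without defects, so
\begin{equation}\label{Wlow}
\sum W\geq\Xi(\Gamma)\ .
\end{equation}

{\it Step 3: The terraces.} By Lemma~\ref{L2}, $z_\Gamma(S)\leq\delta(S)e^{-\beta|S|/200}$. We expand $\ln\Xi(\Gamma)$ with $d(S)=|S|-\ln\delta(S)$ and group the clusters by the smallest rectangle $B$ containing them. Such a cluster has $\prod\delta(S)\leq\delta(B)$ and $\sum|S|\geq|\partial B|/2$. It also contains one of the at most $|\partial B|/2$ vertices on the left side of $B$. The total for $B$ is therefore at most $\delta(B)/2$ in absolute value.

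Define $\Phi(B,\gamma)$ as this total for the single step $\gamma$ over the whole plane, minus the total for no step. Whether loops are compatible with $\gamma$ is decided vertex by vertex, so $\Phi$ has the stated properties.

Consider the contribution of $B$ to $\ln\Xi(\Gamma)-\ln\Xi(\emptyset)$. If $B$ does not meet $\partial\Lambda$ and $N_B\leq1$, it equals $\sum_k\Phi(B,\gamma_k)$. In all cases it differs from this sum by at most $(N_B+1)\delta(B)$. Hence
\[
\Big|\ln\frac{\Xi(\Gamma)}{\Xi(\emptyset)}-\sum_k\sum_{B\subset\Sigma}\Phi(B,\gamma_k)\Big|\leq3A(\Gamma)+O(T+M)\ .
\]
The bounds (\ref{Wup}) and (\ref{Wlow}) also apply to the horizontal interface over $\Lambda$, and they give $Q^0_\Lambda=\Xi(\emptyset)e^{-\beta_1|\Lambda|+O(T+M)}$. This proves (\ref{Qlow}) and (\ref{Qup}). \qed

\subsection{One step as a random walk}

We now cut a step into independent pieces, in the manner of \cite{Ga,DKS,IST}. Let $|\gamma\cap B|$ be the number of visits of $\gamma$ to vertices in $B\cap\Sigma$, and set
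\[
\omega(B)=e^{-3\beta|\partial B|/10}\ ,\quad\chi(B,\gamma)=\Phi(B,\gamma)+2\omega(B)|\gamma\cap B|\ ,\quad\beta_2=\beta_1+2\sum_{B\ni0}\omega(B)\ .
\]
Then $\beta_2\leq\beta+1$, and $\omega(B)\leq\chi\leq3\omega(B)|\gamma\cap B|$ when $\gamma$ meets $B$. Define
\[
\tilde w(\gamma)=\exp\Big(-\beta_2|\gamma|+\sum_{B\subset\Sigma}\chi(B,\gamma)\Big)\ .
\]
We have $\ln(w/\tilde w)=2\sum_{B\not\subset\Sigma}\omega(B)|\gamma\cap B|$. A contour in $\Lambda$ makes at most $CM$ visits to each vertical line, so
\begin{equation}\label{ends}
\tilde w(\gamma)\leq w(\gamma)\leq e^{CM}\tilde w(\gamma)\ .
\end{equation}

A {\it dressed step} is a contour $\gamma$ together with integer multiplicities $\nu_B\geq0$ for the rectangles $B\subset\Sigma$ that meet it. Its weight is $e^{-\beta_2|\gamma|}\prod_B\chi(B,\gamma)^{\nu_B}/\nu_B!$. These weights sum over the $\nu_B$ to $\tilde w(\gamma)$.

We call $x$ a {\it renewal time} if $\gamma$ crosses row $x$ exactly once and no rectangle with $\nu_B>0$ meets the interior of that row. The times $0$ and $T$ are renewal times. Cutting at all renewal times produces {\it pieces} $J$. Pieces can be concatenated freely, and the weight is multiplicative by the locality of $\Phi$.

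A piece has a duration $t(J)$, a vertical displacement $y(J)$, and a size $|J|$, defined as its share of $|\gamma|+\sum\nu_B|\partial B|$. Let $q(J)$ be its weight times $e^{\beta_2t(J)}$. A piece of duration 1 is a vertical segment without rectang, and has $q=e^{-\beta_2|y|}$. The following lemma plays the role of the transverse gap in \cite{LSY}.

\begin{lem}\label{L3}
Let $\alpha=1/10$. For $|b|\leq\beta_2-\frac12$ and $t\geq2$,
\[
\sum_{J:\,t(J)=t}q(J)\,e^{by(J)+3\alpha|J|}\leq\big(Ce^{-3\beta/5}\big)^t\ .
\]
For $t=1$ the sum is at most $C$.
\end{lem}

Hence there is a unique $\lambda(b)\in[0,C]$ for which $\Prob(J)=q(J)e^{by(J)-\lambda(b)t(J)}$ is a probability distribution. By the implicit function theorem $\lambda$ is analytic, with
\[
\lambda'=\frac{\E y}{\E t}\ ,\qquad\lambda''=\frac{\E(y-\lambda't)^2}{\E t}>0\ .
\]
At $b=\pm(\beta_2-\frac12)$, the derivative $\lambda'$ tends to $\pm(e^{1/2}-1)^{-1}=\pm1.54\ldots$ as $\beta\to\infty$. Thus each $|v|\leq5/4$ equals $\lambda'(b)$ for a unique $b$. We use this $b$ from now on, and define
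\begin{equation}\label{fD}
f(v)=\beta_2+bv-\lambda(b)\ ,\qquad D(v)=\lambda''(b)=1/f''(v)\ .
\end{equation}
The function $f$ is analytic, and $f\geq\beta_2-\lambda(0)>0$.

A {\it walk} is an infinite concatenation of independent pieces with law $\Prob$. Consider a dressed step from height $a$ to height $a'=a+vT+O(1)$. By construction its weight is
\begin{equation}\label{walk}
e^{-(\beta_2-\lambda)T-b(a'-a)}=e^{-f(v)T+O(1)}
\end{equation}
times the probability that a walk started at $a$ begins with this dressed step.

\section{Finite $n$ bounds}

We consider $n\geq4$ independent walks along a sequence of parameters with $\rho\to0$ and $v\to v_*$. Write $D=D(v_*)$ and $p=\pi^2D/3$. The number $p\rho^3$ is the pressure of the Girardeau-Tonks gas. In the headings below, `upper' and `lower' refer to the free energy.

The analogue of a Dirichlet box is, for $0<\eta<1/4$, the domain
\[
\Omega=\{y\in\R^n:\ \eta<y_1,\ \ y_k+\eta<y_{k+1}\ (k<n),\ \ y_n<n-\eta\}\ .
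\]
Prescribe initial heights within distance 2 of $(k-\frac12)/\rho$, and final heights within distance 2 of $(k-\frac12)/\rho+vT$. Let $G_T$ be the following event: $T$ is a renewal time of all the walks, they have the prescribed final heights, all their pieces up to time $T$ have size at most $\rho^{-1/2}$, and $(\rho(Y_k(x)-vx))_k\in\Omega$ for $0\leq x\leq T$.

The analogue of a Neumann box is a weight. Given a common renewal time $\Theta$, let $K_k$ be the number of rectangles of walk $k$ up to time $\Theta$, counted with multiplicity, that meet the contour of walk $k+1$. Let
\[
X_k=\sum_{x=1}^\Theta1_{g_k(x)<0}\ ,\qquad V_k=p\rho^3\sum_{x=1}^\Theta\min\{[g_k(x)]_+,2n/\rho\}\ ,
\]
and, with $\eps=5e^{-2\beta/15}$,
\begin{equation}\label{F}
F(\Theta)=\exp\sum_{k=1}^{n-1}\big(2\eps K_k-2X_k-V_k\big)\ .
\end{equation}
We set $F(\Theta)=0$ if $\Theta$ is not a common renewal time. The weight $F$ factorizes at common renewal times.

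\begin{thm}[Finite $n$ bounds]\label{T2}
Fix $n$ and $\eta$, and let
\[
E_{n,\eta}=\frac{\pi^2D}{12}\,\frac{n(n+1)(2n+1)}{(n-(n+1)\eta)^2}\ .
\]
For each $(\rho,v)$ sufficiently far along the sequence, and all large $T$,
\begin{align}
-\ln\Prob(G_T)&\leq(E_{n,\eta}+\eta)\rho^2T+O(1)\ ,\label{ub}\\
-\ln\E F(T)&\geq\tfrac12(n-3)\pi^2D\rho^2T-O(1)\ .\label{lb}
\end{align}
The bound (\ref{lb}) holds for arbitrary initial heights. The terms $O(1)$ are uniform in $T$ and in the heights.
\end{thm}

We need two standard consequences of Lemma~\ref{L3}. First, by Donsker's theorem for triangular arrays and the law of large numbers for the durations, the processes
\[
r\mapsto\rho\big(Y_k(r/\rho^2)-Y_k(0)-vr/\rho^2\big)\ ,
\]
linearly interpolated, converge in law, locally uniformly, to independent Brownian motions with variance $Dr$. The probability of a piece larger than $\rho^{-1/2}$ in a bounded range of $r$ tends to zero.

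Second, let $\Theta_m$ be the first common renewal time $\geq m$. Then $\Theta_m-m$ has exponential tails, uniformly in $m$ and $v$. Indeed, the waiting times $r_k$ to the next renewals form a Markov chain with Lyapunov function $\sum_ke^{r_k}$. Since $\Prob(t=1)\geq\frac12$, this chain reaches $0$ from any bounded set in bounded time with probability bounded below.

\subsection{Upper bound for Theorem~\ref{T2}}

The shift $y_k\mapsto y_k-k\eta$ maps $\Omega$ to the ordered sector of an interval of length $n-(n+1)\eta$. The lowest Dirichlet eigenvalue of $-\frac D2\nabla^2$ in $\Omega$ is therefore the free fermion energy $E_{n,\eta}$ \cite{Gi}.

Let $\mathcal B\subset\Omega$ be a closed ball centered at $(k-\frac12)_k$. Consider the probability that Brownian motion stays in $\Omega$ until time $r$ and is then in the interior of $\mathcal B$. By the eigenfunction expansion we can fix $r$ so large that it is at least $2e^{-(E_{n,\eta}+\eta)r}$ for all starting points in $\mathcal B$.

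Let $m=\lceil r/\rho^2\rceil$ and start the walks at any rescaled position in $\mathcal B$. By the two facts above, for small $\rho$ the following has probability at least $e^{-(E_{n,\eta}+\eta)\rho^2m}$: the conditions on sizes and positions in $G_T$ hold up to time $\Theta_m$, we have $\Theta_m\leq2m$, and the rescaled position at time $\Theta_m$ lies in $\mathcal B$.

We repeat this until the remaining time lies in $[m,3m)$, which takes at most $T/m$ rounds. We then reach the final heights with pieces of duration 1 that follow straight lines, up to rounding. This is allowed because $\mathcal B$ is convex, and its probability is bounded below independently of $T$. This proves (\ref{ub}).

\subsection{A Dyson Lemma for two steps}

\begin{lem}\label{L4}
Let $P\subset\{1,\dots,n-1\}$ contain no two consecutive integers. For all initial heights and all $m$, with $K_k$ and $X_k$ taken up to time $\Theta_m$,
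\[
\E\prod_{k\in P}e^{\alpha K_k-2X_k}\leq4^{|P|}\ .
\]
\end{lem}

\begin{proof}
Consider one pair of walks, cut at the renewal times common to the two. The resulting double pieces $\bf J$ are independent and identically distributed. Let $|{\bf J}|$ be the total size of a double piece and $\xi$ its increment of the gap $g$. The law of $\xi$ is symmetric.

If $\bf J$ has duration $t\geq2$, each of its $t-1$ inner rows lies inside a piece of one of the walks. The durations of the pieces longer than 1 therefore add up to at least $t$. There are at most $4^t$ choices for the renewal times of the two walks, so Lemma~\ref{L3} gives
\begin{equation}\label{double}
\E\big[e^{3\alpha|{\bf J}|};\,t\geq2\big]\leq Ce^{-6\beta/5}\ .
\end{equation}
Let $\mu=e^{|b|-\beta_2}\geq e^{-\beta-1}$. From (\ref{double}) and the explicit weights for $t=1$,
\begin{equation}\label{kin}
\Prob(\xi\neq0)\geq c\mu\ ,\qquad\E\big[e^{2\alpha|\xi|};\,\xi\neq0\big]\leq C\mu\ .
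\end{equation}
For one double piece with initial gap $d$ we have $K\leq|{\bf J}|$, and $K=0$ unless $t\geq2$ and $|{\bf J}|\geq|d|$. Hence
\begin{equation}\label{attr}
\E\big[e^{\alpha K}-1\big]\leq Ce^{-6\beta/5}e^{-\alpha|d|}\ .
\end{equation}

For $L\geq2$ let $\phi(d)=L-e^{-\alpha d}$ if $d\geq0$, and $\phi(d)=2L$ if $d<0$. This function takes the place of the zero-energy scattering solution. We claim that, for a suitable absolute $L$,
\begin{equation}\label{super}
\E\big[e^{\alpha K-2X}\phi(d+\xi)\big]\leq\phi(d)\qquad\hbox{for all }d\in\Z\ .
\end{equation}
If $d+\xi<0$ then $X\geq1$. With $h=e^{-\alpha(d+\xi)}$ it follows that
\[
e^{-2X}\phi(d+\xi)\leq\max\{L-h,L/2\}\leq L\ .
\]
For $d<0$ this and (\ref{attr}) give (\ref{super}). For $d\geq0$ the maximum is at most $L-h+2L^{-1}h^21_{\xi\neq0}$. By symmetry, $\E h\geq e^{-\alpha d}(1+(\cosh\alpha-1)\Prob(\xi\neq0))$. Using (\ref{kin}) and (\ref{attr}), we bound the left side of (\ref{super}) by
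\[
\phi(d)-e^{-\alpha d}\Big(c\mu-\frac{C\mu}L-CLe^{-6\beta/5}\Big)\ .
\]
The first term in the bracket is the soft repulsion and the last is the attraction. The bracket is positive if we first fix $L$ large and then take $\beta$ large. This proves (\ref{super}).

Thus $e^{\alpha K_k-2X_k}\phi(g_k)$, evaluated at the first renewal time $\geq x$ of the pair, is a positive supermartingale in $x$. The filtration is the one that reveals the pair up to that renewal time. Distinct pairs are independent, so the product over $P$ is also a supermartingale, and it remains one if the other walks are revealed. Stop it at $\Theta_m$ and use $\max\phi/\min\phi\leq4$.
\end{proof}

Let $\tilde F=\exp\sum_k(2\eps K_k-X_k)$, so that $F\leq\tilde Fe^{-\sum X_k}$. We separate even and odd $k$ by the Schwarz inequality. Since $8\eps\leq\alpha$, Lemma~\ref{L4} gives
\begin{equation}\label{L2bound}
\E\,\tilde F(\Theta_m)^2\leq2^n\ ,\qquad\hbox{and hence}\qquad\E F(m)\leq2^n\quad\hbox{for all }m\ .
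\end{equation}
These bounds also hold for groups of fewer than $n$ walks.

\subsection{Lower bound for Theorem~\ref{T2}}

We begin with the limiting problem. Let
\[
\mathcal H=-\tfrac D2\nabla^2+p\sum_{k=1}^{n-1}\min\{y_{k+1}-y_k,2n\}
\]
on $\{y_1<\dots<y_n\}$, with Dirichlet boundary conditions. Drop the kinetic energy of $y_1$ and $y_n$, and let $l=y_n-y_1$. The other coordinates are $n-2$ free fermions in an interval of length $l$. Hence
\[
\mathcal H\geq\inf_{l>0}\Big(\frac{\pi^2D(n-2)^3}{6l^2}+p\min\{l,2n\}\Big)=\tfrac12(n-2)\pi^2D\ .
\]
Let $U(r)=\sup_y(e^{-r\mathcal H}1)(y)$. Split the function $1$ at the ball of radius $r^2$ around $y$. For the inner part, use the bound on $\mathcal H$ and the boundedness of $e^{-\mathcal H}$ from $L^2$ to $L^\infty$. For the outer part, use the Gaussian tail. This gives $U(r)=O(r^ne^{-(n-2)\pi^2Dr/2})$. With $E=\frac12(n-3)\pi^2D$ we can therefore fix $r$ such that $e^{Er}U(r)\leq\frac12$.

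Let $m=\lceil r/\rho^2\rceil$. We claim that, far enough along the sequence,
\begin{equation}\label{block}
\E\big[F(\Theta_m)e^{E\rho^2\Theta_m}\big]\leq1\qquad\hbox{for all initial heights.}
\end{equation}
It suffices to consider a sequence of initial heights for which each $\rho g_k(0)$ converges in $[-\infty,\infty]$. We realize the convergence to Brownian motion, and that of $\rho^2\Theta_m$ to $r$, on one probability space. Almost surely, none of the limiting gaps has minimum exactly zero on $[0,r]$. There are then two cases.

If one of the minima is negative, then $\sum X_k\to\infty$. If all are positive, the gaps stay of order at least $1/\rho$ up to time $\Theta_m$, while the pieces have size at most $\rho^{-1/2}$. In this case all $X_k$ and $K_k$ vanish, with probability tending to one.

It follows that $e^{-\sum X_k}1_{\sum K_k\neq0}\to0$ in probability. The factor $e^{E\rho^2\Theta_m}$ tends to $e^{Er}$ in every $L^q$ with $q<\infty$. By (\ref{L2bound}) and H\"older's inequality, the event $\sum K_k\neq0$ contributes $o(1)$ to (\ref{block}). The remaining part $F\,1_{\sum K_k=0}$ is at most 1, and it converges to the Feynman-Kac functional of $\mathcal H$. Its expectation has a limit at most $U(r)$. (An infinite initial gap is a limit of finite ones, by dominated convergence.) This proves (\ref{block}).

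Now put $T_0=0$, and let $T_{i+1}$ be the first common renewal time $\geq T_i+m$. By (\ref{block}), $F(T_i)e^{E\rho^2T_i}$ is a supermartingale. Stop it at the first $i$ with $T_i>T-m$. If $T$ is a common renewal time, then $T_i\leq T$. By (\ref{L2bound}), the factor belonging to the interval from $T_i$ to $T$ has conditional expectation at most $2^n$. Hence
\[
\E F(T)\leq2^ne^{-E\rho^2(T-m)}\ ,
\]
which is (\ref{lb}). \qed

\section{Proof of Theorem~\ref{T1}}

We shall show that
\begin{equation}\label{goal}
\frac{\sigma(\rho(-v,1))-\sigma(0)-\rho f(v)}{\rho^3}\longrightarrow\frac{\pi^2}6D(v_*)
\end{equation}
along every sequence with $\rho\to0$, $v\to v_*$ and $|v|\leq5/4$.

This implies the theorem. Put $v=\tan\theta$, $\rho=s\cos\theta$ and $\tau(\theta)=f(\tan\theta)\cos\theta$. Then $f''(v)=\kappa(\theta)\cos^3\theta$, so $D(v)\rho^3=s^3/\kappa(\theta)$ by (\ref{fD}). By compactness, (\ref{main}) holds uniformly for $|\theta|\leq\arctan(5/4)$. The interiors of the four rotated copies of this sector cover the circle. The resulting functions $\tau$ agree on the overlaps, since each is the radial derivative of $\sigma$ at $0$.

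In both bounds $N$ is a multiple of $n$. We first let $M$ and $T$ tend to infinity with $\rho$, $v$ and the limit of $T/M$ fixed.

\subsection{Upper bound}

Divide the labels into $N/n$ consecutive groups. In (\ref{Qlow}) replace $w$ by the smaller $\tilde w$. Keep only those dressed steps for which the $j$-th group, shifted down by $(j-1)n/\rho$, satisfies the conditions of $G_T$.

All pieces then have size at most $\rho^{-1/2}$. Two vertices of different steps at horizontal distance $d$ thus have vertical distance at least $\eta/\rho-C(d+1)\rho^{-1/2}$. For small $\rho$ the steps are therefore disjoint, and they stay in $\Lambda$. Moreover, a rectangle that meets two of them has perimeter at least $c\eta\rho^{-1/2}$. The steps have at most $NT\rho^{-1/2}$ vertices in all, so
\[
A(\Gamma)\leq NT\rho^{-1/2}e^{-c\eta\rho^{-1/2}}\ .
\]
The groups are independent. Using (\ref{walk}), (\ref{ub}) and $N=\rho M$, we obtain
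\[
\sigma(u)-\sigma(0)-\rho f(v)\leq\rho^3\,\frac{E_{n,\eta}+\eta}n+3\rho^{1/2}e^{-c\eta\rho^{-1/2}}\ .
\]
Divide by $\rho^3$ and let $\rho\to0$, then $\eta\to0$, then $n\to\infty$. The right side tends to $\pi^2D/6$.

\subsection{Lower bound}

Apply Lemma~\ref{L1} with $R=2n/\rho$, where $\rho$ is so small that $p\rho^3R\leq1$. With $X_k$ and $V_k$ taken up to time $T$,
\[
5A-8\Delta\leq p\rho^3(M+1)T+\sum_{k=1}^{N-1}(5A_k-2X_k-V_k)\ .
\]
Insert this in (\ref{Qup}) and use (\ref{ends}). If $B$ meets $\gamma_k$, then $5\delta(B)\leq\eps\omega(B)\leq\eps\chi(B,\gamma_k)$, and so
\[
e^{\chi+5\delta}\leq\sum_{\nu\geq0}\frac{\chi^\nu}{\nu!}\,e^{\eps\nu}\ .
\]
On passing to dressed steps we may thus replace $5A_k$ by $\eps K_k$. We use (\ref{walk}), and then drop the confinement to $\Lambda$ and the conditions on the final heights. The result is
\begin{equation}\label{many}
\frac{Q^u_\Lambda}{Q^0_\Lambda}\leq e^{-Nf(v)T+p\rho^3MT+O(T+M^2)}\ \E\Big[1_{\mathcal R}\prod_{k=1}^{N-1}e^{\eps K_k-2X_k-V_k}\Big]\ ,
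\end{equation}
where the expectation is over $N$ independent walks and $\mathcal R$ is the event that all of them have a renewal at $T$.

We cannot discard the interaction between groups, because it may be attractive. Instead we average over the position of the cuts, as in the sliding method of \cite{CLY}. For each residue class modulo $n$, cut the chain of labels between $k$ and $k+1$ for all $k$ in that class. Each link survives in $n-1$ of these $n$ partitions. Since $(n-1)/n\leq1\leq2(n-1)/n$, the integrand in (\ref{many}) is at most
\[
\prod_{\rm partitions}\Big(\prod_{\rm groups}F_{\rm group}(T)\Big)^{1/n}\ .
\]
Apply H\"older's inequality to the outer product. Within one partition the groups are independent. At least $N/n-1$ of them have $n$ members and obey (\ref{lb}). At most two are shorter, and they obey (\ref{L2bound}). The expectation in (\ref{many}) is therefore at most
\[
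\exp\Big(-\frac{n-3}{2n}\pi^2D\rho^2NT+O(T+M)\Big)\ .
\]

Take logarithms, divide by $|\Lambda|\sim MT$ and pass to the limit. The remaining error is $O(M/T)$. Since (\ref{sigma}) does not depend on the parallelogram, we may now let $T/M\to\infty$. Thus
\[
\sigma(u)-\sigma(0)-\rho f(v)\geq\pi^2D\rho^3\Big(\frac{n-3}{2n}-\frac13\Big)
\]
far enough along the sequence. Letting $n\to\infty$ completes the proof of (\ref{goal}). \qed

\section{The edge of the facet}

The equilibrium crystal is a dilate of the Wulff body of the surface tension \cite{Bo,CP}. Over a point $\x\in\R^2$ of its projection, the upper boundary of this body is at height
\[
z(\x)=\inf_u\big(\sigma(u)-u\cdot\x\big)\ .
\]
By convexity, $\sigma(se_\theta)\geq\sigma(0)+\tau(\theta)s$. The top facet $\{z=\sigma(0)\}$ is therefore the planar convex set with support function $\tau$. Let $\x_\theta$ be its boundary point with outward normal $e_\theta$. The radius of curvature of the boundary at this point is $\kappa(\theta)$.

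\begin{thm}[The exponent $3/2$]\label{T3}
For $\beta\geq\beta_0$, as $d\downarrow0$ and uniformly in $\theta$,
\begin{equation}\label{shape}
z(\x_\theta+de_\theta)=\sigma(0)-\frac{2\sqrt{2\kappa(\theta)}}{3\pi}\,d^{3/2}\,(1+o(1))\ .
\end{equation}
\end{thm}

\begin{proof}
Let $h(\theta')=(\x_\theta+de_\theta)\cdot e_{\theta'}-\tau(\theta')$. Then $h(\theta)=d$. Since $\kappa>0$, we have $h(\theta')\leq d-c'|e_{\theta'}-e_\theta|^2$ for some $c'>0$ depending only on $\beta$. Now
\[
\sigma(0)-z=\sup_{s\geq0,\,\theta'}\Big(sh(\theta')-\big[\sigma(se_{\theta'})-\sigma(0)-s\tau(\theta')\big]\Big)\ .
\]
Fix a small $s_1>0$. By Theorem~\ref{T1} and convexity, the square bracket is at least a positive multiple of $s_1^2s$ for $s\geq s_1$. As $d\to0$, the supremum may therefore be restricted to $s<s_1$ and $|e_{\theta'}-e_\theta|^2\leq d/c'$. Since $s_1$ is arbitrary, the bracket may be replaced by $(1+o(1))\pi^2s^3/(6\kappa(\theta))$. Maximizing $sd-\pi^2s^3/(6\kappa)$ over $s$ gives (\ref{shape}).
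\end{proof}

\noindent{\it Remark.} The Gaussian curvature of the surface given by the leading terms in (\ref{shape}) tends to $1/\pi^2$ at the edge, for all $\theta$ and $\beta$. This is the universal jump predicted in \cite{AAY}. We have not shown that (\ref{shape}) can be differentiated twice. Both theorems are expected to hold up to the roughening temperature, which is beyond the range of our expansions.

\appendix
\section{Appendix: Proof of the combinatorial Lemmas}

\begin{proof}[Proof of Lemma~\ref{L1}]
Take a configuration with steps $\Gamma$ and $\ell+o=\Delta$. Call a horizontal face {\it inverted} if it has $-$ below and $+$ above. There are $o/2$ such faces.

Fix $B$. Let $i<j$ be successive members of the set of labels whose steps meet $B$, and suppose $j>i+1$. Either slice $i+1$ has a loop edge touching $B$, or it is constant on the squares touching $B$. Slices $i$ and $j$ take both values on these squares. In the second case one of the corresponding columns therefore contains an inverted face at a height in $[i,j-1]$. Different pairs $(i,j)$ give different loop edges or faces.

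Thus $[N_B-1]_+$ is at most the number of $k$ for which $B$ meets $\gamma_k$ and $\gamma_{k+1}$, plus the number of loop edges and inverted faces whose projections touch $B$. The sum of $\delta(B)$ over the $B$ touching a given square is at most 1. This gives the first inequality.

Next fix a row $x<T$. Let $\ell_x$ be the number of loop edges across it, and $i_x$ the number of inverted faces over it. Define $\tilde Y_k$ like $Y_k(x)$, but including the loops of slice $k$, oriented with $+$ on their left. The number of $+$ spins in this row of slice $k$, up to a large ordinate $y_0$, is $y_0-\tilde Y_k$. Hence
\[
\sum_k[\tilde Y_k-\tilde Y_{k+1}]_+\leq i_x\ ,\qquad\tilde Y_N-\tilde Y_1\leq M+1\ ,
\]
and therefore $\sum_k[\tilde Y_{k+1}-\tilde Y_k]_+\leq M+1+i_x$. A slice with $\tilde Y_k\neq Y_k(x)$ has at least two loop edges across the row. So $g_k(x)=\tilde Y_{k+1}-\tilde Y_k$ for all but at most $\ell_x$ values of $k$. For $x=T$ the gaps are positive and their sum is at most $M$. Summation over $x$ gives the other two inequalities.
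\end{proof}

\begin{proof}[Proof of Lemma~\ref{L2}]
Let $a=\ell+\sum|\C|$, so that $W\leq e^{-0.8\beta a-\beta o}$. The smallest rectangle around a loop has perimeter at most the length of the loop. For the projection of $\C$ the perimeter is at most $|\C|$, because each unit of width, in either direction, requires two vertical faces parallel to that direction. A column with several horizontal faces has perimeter 4 and contributes at least 2 to $o$. These perimeters are subadditive for connected unions, so
\[
\prod_i\delta(S_i)\geq e^{-\beta(a+2o)/3}\ .
\]
Also $\sum_i|S_i|\leq4(a+o)$. For $\beta\geq320$ it follows that
\begin{equation}\label{split}
We^{8(\ell+o)}\leq e^{-0.4\beta a-\beta o/4}\prod_i\delta(S_i)e^{-\beta|S_i|/160}\ .
\end{equation}
It remains to sum the first factor.

Call a connected component in $\R^3$ of the union of the defects an {\it element} if it contains a loop or a decoration. The interface is connected and the decorations touch it. Hence each element has a vertex on a face of the interface that is not a defect. This face can be taken to be a face of a step, or the only horizontal face of a column, possibly outside $\Lambda$.

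Choose such a vertex as the {\it anchor} of the element. We describe it by its projection $\x$ together with either a step through $\x$ (and a choice of top or bottom) or one of the four columns at $\x$. If $N_\x$ steps pass through $\x$, there are at most $4(1+N_\x)$ descriptions at $\x$. We also note the {\it shape} of the element relative to its anchor, i.e., its oriented loop faces, its horizontal defect faces and its decorations.

Together with $\Gamma$, these data determine the decorated interface. To see this, assign to each column the number of $+$ spins above height 0 minus the number of $-$ spins below. The increment of this number across an edge is the signed number of vertical faces over that edge, which is known without knowing the heights of the elements. In a column with a single horizontal face, the number is the height of that face. This determines the heights of all anchors, hence all loops and decorations, and hence all spins.

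There are at most $3o/2$ horizontal defect faces. We may thus give a shape the weight $e^{-0.4\beta a'-\beta h'/6}$, where $a'\geq4$ is its share of $a$ and $h'$ is its number of horizontal defect faces. For a large absolute $c_1\leq\beta/6$, this weight is at most $Ce^{-1.6\beta}e^{-c_1(a'+h')}$.

A shape that covers $j$ distinct faces has $a'+h'\geq j$. There are at most $C^j$ choices of these faces, their types and their orientations. The sum of $\prod e^{-c_1|\C|/2}$ over the sets of decorations contained in them is at most $e^j$. So the shapes at a given anchor have total weight at most $Ce^{-1.6\beta}$.

Summing over all sets of anchored shapes bounds the sum of the first factor in (\ref{split}) by
\[
\exp\Big(e^{-3\beta/2}\sum_{\x}\big(2+[N_\x-1]_+\big)\Big)\ ,
\]
where $\x$ runs over the vertices of the shadow. The term 2 is absorbed by changing 160 to 200. The other term is at most $A(\Gamma)$, because a unit square has $\delta=e^{-4\beta/3}\geq4e^{-3\beta/2}$. The proof over the whole plane is the same.
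\end{proof}

\begin{proof}[Proof of Lemma~\ref{L3}]
The case $t=1$ is a geometric series. Let $J$ have duration $t\geq2$ and $t-1+2k$ edges across its inner rows. Let it have $i$ rectangles, of total perimeter $P$, both counted with multiplicity.

Each inner row is crossed at least three times or is covered by a rectangle, and $B$ has width at most $|\partial B|/2-1$. So $t-1\leq k+P/2-i$ and $k+i\geq1$, which gives $2k+P/2\geq t$. For a large absolute $c_1$ we therefore have
\[
e^{-2k\beta_2}\prod_B\omega(B)^{\nu_B}\leq e^{-(3\beta/5-c_1)t}\,e^{-c_1(2k+P/2)}\ .
\]
We take out the first factor on the right. The sum over the $\nu_B$, including their share of $e^{3\alpha|J|}$, is then at most
\[
\exp\Big(3\sum_B|\gamma\cap B|\,e^{-(c_1/2-3\alpha)|\partial B|}\Big)\leq e^{\alpha|\gamma|}\ ,
\]
where $\gamma$ is the contour of the piece.

This contour consists of $t+2k$ vertical segments, possibly of length zero, joined by horizontal edges. Each vertical edge now carries a factor at most $e^{-\beta_2+|b|+4\alpha}\leq e^{-1/10}$. The sum over contours is thus at most $C^{t+2k}$, with $C$ independent of $c_1$. Finally, $\sum_kC^{t+2k}e^{-2kc_1}\leq2C^t$ if $c_1$ is large enough.
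\end{proof}

\end{document}
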